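\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{algo}[thm]{Algorithm}

\newcommand{\A}{\mathbb A}
\newcommand{\F}{\mathbb F}
\newcommand{\Z}{\mathbb Z}
\newcommand{\cA}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cP}{\mathcal P}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cY}{\mathcal Y}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fh}{\mathfrak h}
\newcommand{\tGamma}{\tilde\Gamma}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\U}{U}
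\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PGU}{PGU}
\DeclareMathOperator{\PSU}{PSU}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Cay}{Cay}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Nm}{N}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}

\begin{document}

\title[Unitary Ramanujan complexes]{Explicit constructions of unitary Ramanujan complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the Bruhat--Tits building of every hermitian space of
dimension $d\geq 3$ over a local field of positive characteristic covers
infinitely many Ramanujan complexes. For the quasi-split unramified unitary
groups, and for all the ramified ones in odd characteristic, we give such
complexes explicitly, in every dimension, as Cayley complexes of finite
linear and unitary groups.
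\end{abstract}

\maketitle

\section{Introduction}

Ramanujan complexes were obtained in \cite{Li,LSV1,LSV2,Sa} as finite
quotients of the building of $\PGL_d(F)$, where $F=\F_q((y))$. The main
theorem of Lubotzky, Samuels and Vishne \cite{LSV2} presents such quotients
as Cayley complexes of the groups $\PGL_d(q^e)$. All of them have type
$\tilde A_{d-1}$. Our aim is to extend that theorem to the buildings of
unitary groups, and so to the types $\tilde B_n$ and $\tilde C_n$.

Two new ingredients are needed. The first is a unitary counterpart of the
Cartwright--Steger lattice \cite{CS}: a group $\Gamma$ which acts simply
transitively on the vertices of one type. The second is the Ramanujan
property for unitary groups of division algebras over function fields.

Let $E$ be a separable quadratic $F$-algebra, $V$ a non-degenerate
hermitian space of rank $d$ over $E$, and $\B(V)$ the building of $\SU(V)$.
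The explicit construction covers three cases:
\begin{itemize}
\item[(u)] $E/F$ is an unramified field extension and $\U(V)$ is
quasi-split;
\item[(r)] $q$ is odd, $E/F$ is ramified, and $V$ is arbitrary;
\item[(s)] $q\geq 4$ and $E=F\times F$, so that $\U(V)=\GL_d(F)$.
\end{itemize}

\begin{thm}\label{main}
Let $q$ be a prime power, $d\geq 3$, $e\geq 3$, and let $V$ be as in
{\rm (u)}, {\rm (r)} or {\rm (s)}. Let $G_0$ be either one of the groups
$\PSL_d(q^e)$ and $\PSU_d(q^e)$.

Then there is a group $G$ between $G_0$ and $\PGL_d(q^e)$, respectively
$\PGU_d(q^e)$, with explicit generators, whose Cayley complex is a
Ramanujan complex covered by $\B(V)$. In cases {\rm (u)} and {\rm (r)} we
have $[G:G_0]\leq 2$, and $G=G_0$ if $d$ is odd or $q$ is even.
\end{thm}

In case (s) the Cayley complex is the clique complex of the Cayley graph,
as in \cite{LSV2}; what is new there is that $G$ may be unitary. In the
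other two cases $\U(V)$ has several orbits of vertices, and the generators
come arranged in a family $\cS$ of subsets of $G$, each containing $1$. The
\emph{Cayley complex} $\Cay(G;\cS)$ then has the sets $gS$ ($g\in G$,
$S\in\cS$) as vertices, and the chains under inclusion as cells. In
dimension one this is essentially a Cayley bigraph in the sense of
\cite{EFMP}. The generators are given by \eqref{gens}--\eqref{gens-s}
below.

For the existence of Ramanujan quotients no restriction is needed. In
particular, wild ramification is allowed.

\begin{thm}\label{exist}
Let $F$ be a local field of positive characteristic, $E/F$ a separable
quadratic extension, and $V$ a non-degenerate hermitian space of dimension
$d\geq 3$ over $E$. Then $\B(V)$ covers infinitely many Ramanujan
complexes.
\end{thm}

First \cite{Fi} proved the same statement for the buildings of
$\PGL_n(\Delta)$, where $\Delta$ is a central division algebra over $F$.
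Together, the two results settle the existence problem in positive
characteristic and rank at least two.

\begin{cor}\label{all}
Let $\mathbf G$ be a simply connected, absolutely almost simple group of
rank at least $2$ over a local field $F$ of positive characteristic. If
$\mathbf G(F)$ has a cocompact lattice, then its building covers infinitely
many Ramanujan complexes.
\end{cor}

The closest earlier work is that of Dalal, M\'inguez and Zou \cite{DMZ},
which follows \cite{BC,EP,EFMP} for $d=3$. They obtain Ramanujan quotients
of unitary buildings in characteristic zero, relying on the endoscopic
classification for unitary groups, and they make an example with $d=5$
explicit. The class number one condition which they use bounds $d$ in
characteristic zero (see \cite{MS}). They leave two problems open: to prove
the Ramanujan property over function fields, where the endoscopic
classification is not available, and to extend \cite{CS} to unitary groups
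of arbitrarily high rank. Theorems \ref{tempered} and \ref{simply} answer
these. Lomel\'i \cite{Lo} proves the Ramanujan conjecture for globally
generic cusp forms on quasi-split unitary groups over function fields, but
cocompact lattices come from anisotropic groups, to which this does not
apply.

In place of the endoscopic classification we use an identity between the
traces of two finite matrices, which we prove by a bijection. It is an
elementary form of quadratic base change, and it draws on three known
ideas: unitary groups of division algebras have no endoscopy \cite{Ko2,Cl};
unit elements of Hecke algebras can be matched directly \cite{Ko1}; and so
can double cosets of contracting elements \cite{Lab}. The identity reduces
the problem to Lafforgue's theorem \cite{Laf}. The global
Jacquet--Langlands correspondence, which was assumed in \cite{LSV2}, is now
proved \cite{BR}, so our results are unconditional.

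Section \ref{sec:build} describes the buildings by means of lattices. The
group $\Gamma$ and its generators are constructed in Sections
\ref{sec:alg}--\ref{sec:gamma}. Section \ref{sec:trace} contains the trace
identity, from which the Ramanujan property, Theorem \ref{exist} and
Corollary \ref{all} are derived in Section \ref{sec:ram}. In Section
\ref{sec:fin} we identify the finite quotients, prove Theorem \ref{main},
and summarize the construction as an algorithm. We end with an example and
a list of notation.

\section{Unitary buildings}\label{sec:build}

We use the Ramanujan property in its strongest form.

\begin{defn}
Let $\B$ be the building of a reductive group over $F$, let $\mathcal G$ be
its group of $F$-points modulo the center, and let $\Lambda$ be a cocompact
lattice in $\mathcal G$. The quotient $\Lambda\backslash\B$ is
\emph{Ramanujan} if every irreducible subrepresentation of
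$L^2(\Lambda\backslash\mathcal G)$ is tempered or one-dimensional.
\end{defn}

The definitions of \cite{LSV1} and of \cite{Lu,DMZ} ask this only of the
spherical and the Iwahori-spherical subrepresentations, respectively.

Let $V$ be as in (u), (r) or (s), let $\cO_E$ be the ring of integers of
$E$, and let $\varpi$ generate its radical. The dual of an $\cO_E$-lattice
$L\subset V$ is denoted $L^\#$. After rescaling the form we may assume that
$V$ contains a self-dual lattice $L_0$. For self-dual lattices put
$$\partial(L,L')=\min\{m\geq 0:\ \varpi^mL'\subseteq L\}.$$
This is symmetric by duality, so it is a $\U(V)$-invariant metric.

In case (s), $V=F^d\times F^d$, and a self-dual lattice $L$ is determined
by its first component $L^1$, which is an arbitrary lattice in $F^d$. The
vertices of $\B=\B(V)$ are the homothety classes of the $L^1$. Two of them
are adjacent if they have representatives with
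$yL^1\subsetneq L'^1\subsetneq L^1$, and the cells are the cliques.

For the rest of this section we are in case (u) or (r). The vertices of
$\B$ are then the lattices $M$ with
$$\varpi M^\#\subseteq M\subseteq M^\#,$$
and the cells are the chains of such lattices \cite{BT,AN}. The type is
$\tilde C_n$, where $n$ is the Witt index of $V$, with one exception. If
$E/F$ is ramified and $d=2n$, the building has type $\tilde B_n$, and the
complex just described is the subdivision in which each chamber is cut in
two. We work with this subdivision. It can be undone in any quotient by
erasing the vertices with $\dim M^\#/M=d-2$, which are midpoints of edges.

The \emph{shadow} of a vertex $M$ is the set of self-dual lattices which
contain it. The space $M^\#/M$ over $\cO_E/\varpi$ carries a non-degenerate
form, hermitian in case (u) and alternating in case (r). Comparing volumes
with $L_0$ shows that its dimension is even, so it is hyperbolic. The
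shadow corresponds to the set of its Lagrangian subspaces. Every Lagrangian
has a complementary one, so $M$ is the intersection of its shadow. Hence
$M\subseteq M'$ if and only if the shadow of $M$ contains that of $M'$.
Shadows have diameter at most $1$, because
$\varpi L'\subseteq\varpi M^\#\subseteq M\subseteq L$ for any two members
$L,L'$.

\begin{prop}\label{cover}
Let $\Gamma$ be a subgroup of $\U(V)$ modulo its center, acting simply
transitively on the self-dual lattices. Let $\cS$ be the family of the sets
$$S_M=\{g\in\Gamma:\ M\subseteq gL_0\},$$
for the vertices $M\subseteq L_0$. Let $\Lambda$ be a normal subgroup of
$\Gamma$ with $\partial(L_0,gL_0)\geq3$ for all $1\neq g\in\Lambda$. Then
$\B\to\Lambda\backslash\B$ is a covering of simplicial complexes, and
$\Lambda\backslash\B\cong\Cay(\Gamma/\Lambda;\cS)$.
\end{prop}

\begin{proof}
Identify the self-dual lattices with $\Gamma$. The shadows become the sets
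$gS_M$, so $\B=\Cay(\Gamma;\cS)$. Since $\Lambda$ is normal, the projection
to $\Gamma/\Lambda$ is injective on every set of diameter at most $2$, and
in particular on the union of two shadows which meet.

Let $A,B$ be shadows such that the image of $A$ is contained in the image
of $B$. Some $g\in\Lambda$ satisfies $gA\cap B\neq\emptyset$. Injectivity
on $gA\cup B$ gives $gA\subseteq B$, and injectivity on $B$ shows that $g$
is unique. Thus $\Lambda$ acts freely on the vertices of $\B$, its orbits
are the vertices of $\Cay(\Gamma/\Lambda;\cS)$, and a chain in the latter
complex lifts uniquely once one of its members has been lifted.
\end{proof}

\section{The algebra and its involution}\label{sec:alg}

Let
$$\cA=\F_{q^d}[z,z^{-1}],\qquad z\alpha=\alpha^qz\quad(\alpha\in\F_{q^d}),$$
be the ring of skew Laurent polynomials. This is the ring behind the
constructions of \cite{CS,LSV2,Sa}. It is an Azumaya algebra of degree $d$
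over its center $R=\F_q[t,t^{-1}]$, where $t=z^d$. It is a domain, its
units are the non-zero monomials, and its right ideals are principal, by
division with remainder. Put $K=\F_q(t)$ and $D=\cA\otimes_RK$.

We equip $D$ with the involution given by
$$\Big(\sum\alpha_iz^i\Big)^*=\sum z^{-i}\alpha_i,$$
which is essentially Ore's adjoint of an additive polynomial \cite{Ore}. It
sends $t$ to $t^{-1}$. Its fixed field in $K$ is
$$k=\F_q(\tau),\qquad \tau=t+t^{-1},$$
and $K/k$ is separable in every characteristic.

The infinite place $w$ of $k$ splits into the places $t=0$ and $t=\infty$.
The completions of $D$ at these places are the division rings
$\F_{q^d}((z))$ and $\F_{q^d}((z^{-1}))$. Their valuations $\ord_0$ and
$\ord_\infty$ are interchanged by $*$. If both vanish on $x\in D$, then $x$
has residues $x(0),x(\infty)\in\F_{q^d}^\times$, and $x^*(0)=x(\infty)$.

Choose $b$, and a polynomial $\varpi\in\F_q[t]$, as follows:
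$$\begin{array}{lll}
\text{(u)}& b\in\F_{q^2}^\times\text{ of order }q+1,&\varpi=(t-b)(t-b^{-1});\\
\text{(r)}& b=\pm1,&\varpi=t-b;\\
\text{(s)}& b\in\F_q^\times,\ b\neq\pm1,&\varpi=(t-b)(t-b^{-1}).
\end{array}$$
Set $y=\tau-(b+b^{-1})$, and let $v_0$ be the place $y=0$ of $k$. The
completion is $F=\F_q((y))$, and $E=K\otimes_kF$ is unramified, ramified or
split, according to the case. The radical of $\cO_E$ is generated by
$\varpi$, and $\cA[1/y]=\cA[1/\varpi]$. For odd $q$, the two ramified
quadratic extensions of $F$ are interchanged by an automorphism of $F$, so
nothing is lost by considering only one of them.

\begin{prop}\label{local}
There are a hermitian space $V$ over $E$ and a self-dual lattice
$L_0\subset V$ such that $D\otimes_kF=\End(V)$, the involution $*$ is the
adjoint, and $\cA\otimes_R\cO_E=\End(L_0)$. Up to similarity, every space
as in {\rm (u)}, {\rm (r)} or {\rm (s)} is obtained for a suitable $b$.
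\end{prop}

\begin{proof}
Azumaya algebras over $\cO_E$ split, so $\cA\otimes_R\cO_E=\End(L_0)$ for a
free module $L_0$. The involution is adjoint to a hermitian form on
$V=L_0\otimes E$, determined up to $F^\times$. As $\End(L_0)$ is
$*$-stable, $L_0^\#=\varpi^iL_0$ for some $i$. In cases (u) and (s) we
rescale the form to get $i=0$. There is only one similarity class to
consider in these cases.

In case (r) we rescale to get $i\in\{0,-1\}$. The involution of
$\cA/\varpi\cA=\End(L_0/\varpi L_0)$ is then adjoint to a symmetric form if
$i=0$, and to an alternating form if $i=-1$. The simple module of this
algebra is
$$W_b=\{x\in\overline{\F}_q:\ x^{q^d}=bx\},$$
with $z$ acting as $x\mapsto x^q$. On $W_b$, the involution is adjoint to
the symmetric form $\tr_{\F_{q^d}/\F_q}(xx')$. Hence $i=0$.

For odd $d$ all hermitian spaces of dimension $d$ are similar. For even $d$
there are two classes, distinguished by the discriminant of the form on
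$L_0/\varpi L_0$. We have $W_{-1}=\sqrt\epsilon\,W_1$ for a non-square
$\epsilon\in\F_{q^d}$. So the discriminants for $b=1$ and $b=-1$ differ by
the non-square $\Nm_{\F_{q^d}/\F_q}(\epsilon)$, and both classes occur.
\end{proof}

\section{A simply transitive action on self-dual lattices}\label{sec:gamma}

\begin{defn}
Let
$$\tGamma=\{g\in\cA[1/y]:\ g^*g=1,\ \ord_0(g)=0\}\subset\U(V),$$
and let $\Gamma=\tGamma/(\tGamma\cap K)$.
\end{defn}

For $g\in\tGamma$ we also have $\ord_\infty(g)=\ord_0(g^*)=0$.

\begin{thm}\label{simply}
The group $\tGamma/\{\pm1\}$ acts simply transitively on the self-dual
lattices of $V$.
\end{thm}

\begin{proof}
Let $L$ be self-dual and $m=\partial(L_0,L)$. The right ideal
$$I=\{x\in\cA:\ xL_0\subseteq\varpi^mL\}$$
contains $\varpi^{2m}$. Write $I=P\cA$, where $P\in\F_{q^d}[z]$ is monic
and $P(0)\neq0$. Then $P$ is invertible in $\cA[1/y]$. Since
$\cA/\varpi^{2m}\cA=\End(L_0)/\varpi^{2m}\End(L_0)$, the completion of $I$
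is $\Hom(L_0,\varpi^mL)$. Therefore
$$PL_0=\varpi^mL,\qquad \cA/P\cA\cong\Hom(L_0,L_0/\varpi^mL).$$
Counting dimensions over $\F_q$ gives $\deg_zP=\dim L_0/\varpi^mL$. By
duality this equals $\dim L/\varpi^mL_0$, and the two add up to
$\dim L/\varpi^{2m}L=2md\deg_t\varpi$. So $P$ and $\varpi^m$ have the same
degree in $z$.

Put $x=P/\varpi^m$. Then $xL_0=L$, $\ord_0(x)=\ord_\infty(x)=0$, and
$x(\infty)=1$. The dual of $xL_0$ is $(x^*)^{-1}L_0$, so $x^*xL_0=L_0$.
Being also a unit of $\cA[1/y]$, the element $x^*x$ is a unit of $\cA$,
that is, a monomial. Evaluating at $0$ we find
$$x^*x=\alpha,\qquad\text{where }\alpha=x(0)\in\F_{q^d}^\times.$$

We claim that $\alpha$ is a square. Let $r(t)=\Nrd(x)$. Then
$r(t)r(t^{-1})=\Nm_{\F_{q^d}/\F_q}(\alpha)$. The two factors have the same
order at $t=1$, so this order is zero and the norm of $\alpha$ is $r(1)^2$.
An element of $\F_{q^d}^\times$ whose norm is a square is itself a square.
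It follows that
\begin{equation}\label{gL}
g_L=\varpi^{-m}P\,\alpha^{-1/2}
\end{equation}
belongs to $\tGamma$, and $g_LL_0=L$.

Finally, an element of $\tGamma$ which fixes $L_0$ is a unit of $\cA$ with
$\ord_0=0$. So it is a constant, and $g^*g=1$ says that its square is $1$.
\end{proof}

In cases (u) and (r), unitary scalars fix $L_0$. Thus
$\Gamma=\tGamma/\{\pm1\}$, and Proposition \ref{cover} applies to $\Gamma$.
The family $\cS$ can be described without mentioning lattices. We have
$\partial(L_0,gL_0)\leq1$ if and only if $\varpi g\in\cA$, so the elements
with this property form the set
\begin{equation}\label{gens}
\Sigma=\{Q/\varpi:\ Q\in\F_{q^d}[z],\ \deg_zQ=\deg_z\varpi,\
Q^*Q=\varpi^*\varpi\}/\{\pm1\}.
\end{equation}
The degree here is $2d$ in case (u) and $d$ in case (r). For $g\in\Sigma$
the lattice $M=L_0\cap gL_0$ is a vertex, with $M^\#=L_0+gL_0$. Every
vertex $M\subseteq L_0$ arises in this way, from a Lagrangian complementary
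to $L_0/M$. Since $M\subseteq g'L_0$ is equivalent to
$g'L_0\subseteq M^\#$, we get
\begin{equation}\label{blocks}
\cS=\{\Sigma\cap(\cA+g\cA):\ g\in\Sigma\}.
\end{equation}
The set $\Sigma$ generates $\Gamma$, because $\B$ is connected.

The vertices $M\subseteq L_0$ correspond, by
$M\mapsto\varpi M^\#/\varpi L_0$, to the totally isotropic subspaces of
$L_0/\varpi L_0$. Let $n_j$ be the number of these of dimension $j\geq0$.
Counting complementary Lagrangians gives $|\Sigma|=\sum_jn_jq^{j^2}$ in
case (u), and $|\Sigma|=\sum_jn_jq^{j(j+1)/2}$ in case (r).

In case (s), order the factors of $E$ so that $t\equiv b$ in the first. The
scalar $\zeta=(t-b)/(bt-1)$ lies in $\tGamma$, and it takes $L^1$ to
$yL^1$. By Theorem \ref{simply}, $\tGamma\cap K=\pm\zeta^{\Z}$, and
$\Gamma$ acts simply transitively on all the vertices of $\B$. The
condition $yL_0^1\subseteq(gL_0)^1\subseteq L_0^1$ means that
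$(bt-1)g\in\cA$. So the neighbors of the base vertex are given by the
non-central elements
\begin{equation}\label{gens-s}
\pm\frac{Q}{bt-1},\qquad Q\in\F_{q^d}[z],\quad\deg_zQ=d,\quad
Q^*Q=(bt-1)(bt^{-1}-1).
\end{equation}

\section{A trace identity}\label{sec:trace}

In this section and the next, $K/k$ is any separable quadratic extension of
global function fields, of characteristic $p$, with conjugation
$x\mapsto\bar x$. Let $D$ be a central division algebra of degree $d\geq2$
over $K$, with an involution $*$ extending the conjugation. We write $\A$
for the ad\`eles of $k$. For a place $v$ of $k$, a subscript $v$ denotes
the tensor product with $k_v$, and $y_v$ is a uniformizer of $k_v$. Put
$\theta(g)=(g^*)^{-1}$. Let $\U$ be the algebraic group over $k$ of fixed
points of $\theta$, and $\SU$ its subgroup of reduced norm one. We assume
that two places are given:
\begin{itemize}
\item a place $w$, split in $K$, such that $D_w$ is a product of two
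division algebras;
\item a place $v_0$ such that $D_{v_0}\cong\operatorname{M}_d(K_{v_0})$.
\end{itemize}
Fix a cocharacter $\lambda$ of $\SU$ defined over $k_{v_0}$. Let $a$ be the
ad\`ele with $a_{v_0}=\lambda(y_{v_0})$ and $a_v=1$ for $v\neq v_0$. We
will compare the Hecke operators defined by $a$ on $\U$ and on $D^\times$.

Fix $\omega\in K$ with $\omega+\bar\omega=1$, taking $\omega=1/2$ if
$p\neq2$. Let $\epsilon=\omega$ if $p=2$, and otherwise choose
$\epsilon\in K^\times$ with $\bar\epsilon=-\epsilon$. Let $\eta$ be the
quadratic character of $\A^\times$ attached to $K/k$. Fix a character $\mu$
of $K^\times\backslash\A_K^\times$ which extends $\eta$ and is unramified
at $w$. It exists because the intersection of $\A^\times$ with
$K^\times\cO_{K_w}^\times$ is $k^\times\cO_{k_w}^\times$, on which $\eta$
is trivial.

We now choose a compact open subgroup $H=\prod H_v$ of $D_\A^\times$. Let
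$\cD_w$ be the maximal order of $D_w$, and for the other places let $\cD_v$
be the lattice spanned by a fixed $k$-basis of $D$. Let $\cP$ be a finite
set of places, containing $v_0$ but not $w$, and so large that for
$v\notin\cP$:
\begin{itemize}
\item $K_v/k_v$ and $\mu_v$ are unramified, and $\cD_v$ is a $*$-stable
maximal order;
\item every hermitian unit of $\cD_v$ is $g^*g$ for some
$g\in\cD_v^\times$.
\end{itemize}
The second condition is trivial at split places. At almost all the other
places it is the uniqueness of unimodular hermitian lattices. For
$v\notin\cP$ put $H_v=\cD_v^\times$.

Let $v\in\cP$. Then $D_v=\bigoplus_iD^i$, where $a_vxa_v^{-1}=y_v^ix$ for
$x\in D^i$. Each $D^i$ is $*$-stable, as $a_v^*=a_v^{-1}$. Choose a graded
$\cO_{k_v}$-lattice $\fh$ in the space of hermitian elements of $D_v$, and
set
$$\fa=y_v^m(\fh\oplus\epsilon\fh),\qquad H_v=1+\fa.$$
The lattice $\fa$ is graded. It is stable under $*$ and under
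$x\mapsto\omega x+\bar\omega x^*$, and it contains $\omega x$ for each of
its hermitian elements $x$. We take any $m$ so large that
\begin{equation}\label{small}
\fa^2+\omega\bar\omega\,\fa^2\subseteq y_v\fa,
\end{equation}
and that $\mu_v$ is trivial on each element of $K_v^\times$ which is a
product of at most $d$ eigenvalues of an element of $H_v$ (componentwise,
if $v$ splits).

By \eqref{small}, $H_v$ is a $\theta$-stable pro-$p$ group, with normal
subgroups $H_v(r)=1+y_v^r\fa$ for $r\geq0$. Splitting $\fa$ into its parts
of positive, zero and negative degree gives, by successive approximation,
Iwahori factorizations
$$H_v=H_v^+H_v^0H_v^-,\qquad H_v(r)H_v^0=H_v^+(r)H_v^0H_v^-(r).$$
The factorization of an element is unique, and $\theta$ preserves each of
the three factors. So the subgroups of $\theta$-fixed points factor in the
same way. We put $J=H\cap\U(\A)$, and similarly define $J_v$, $J_v^\pm$ and
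$J_v^0$. Note that $J_w$ is the maximal compact subgroup of $\U(k_w)$.

Let $D_\A^1$ be the group of ad\`eles whose reduced norm has absolute value
$1$. As $D$ is a division algebra, the sets
$$X=\U(k)\backslash\U(\A)/J,\qquad Y=D^\times\backslash D_\A^1/H$$
are finite. Define an operator $T$ on functions on $X$, and operators
$\tilde T,\Theta$ on functions on $Y$, by
$$T\varphi(g)=\sum_{xJ\subseteq JaJ}\varphi(gx),\qquad
\tilde T\varphi(g)=\sum_{xH\subseteq HaH}\varphi(gx),\qquad
\Theta\varphi=\varphi\circ\theta.$$
By the Iwahori factorization, $T^n$ and $\tilde T^n$ are the operators of
the double cosets of $a^n$. The number of terms in each sum is given by the
modulus of $a$ on the corresponding unipotent radical. Since
$D_{v_0}=\operatorname{Lie}(\U)(k_{v_0})\otimes_kK$, these numbers are
$$\kappa=|JaJ/J|\qquad\text{and}\qquad|HaH/H|=\kappa^2.$$

\begin{thm}\label{trace}
For every $n\geq1$, $\ \tr(T^{2n})=\tr(\Theta\tilde T^n)$.
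\end{thm}

We begin with two local lemmas. In both, $v\in\cP$ and the subscript $v$ is
omitted.

\begin{lem}\label{contract}
Every element of $Ha^nH$ has the form $g^*a^nx_0g$, with $g\in H$ and
$x_0\in H^0$. The same holds with $J,J^0$ in place of $H,H^0$.
\end{lem}

\begin{proof}
Write $x\sim g^*xg$ for $g\in H$. Then $xg\sim\theta(g)x$ and
$gx\sim x\theta(g)$. In particular, every element of $Ha^nH$ is equivalent
to an element of $a^nH$.

Suppose $x=a^nx_+x_0x_-$, with $x_\pm\in H^\pm(r)$ and $x_0\in H^0$. Both
$a^{-n}\theta(x_-)a^n$ and $x_+'=a^nx_+a^{-n}$ lie in the normal subgroup
$H(r+1)$. Hence, for some $x'\in H(r+1)$,
$$x\sim\theta(x_-)a^nx_+x_0=a^nx_+x'x_0=x_+'a^nx'x_0
\sim a^nx'x_0\theta(x_+').$$
The last element is in $a^nH(r+1)H^0$. So the class of $x$ meets
$a^nH(r)H^0$ for every $r$. The class is compact, so it meets $a^nH^0$. For
$J$, run the same argument inside the fixed points of $\theta$.
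\end{proof}

For an invertible element $\delta$ put $\cN(\delta)=\theta(\delta)\delta$.
One checks directly that $\gamma=\cN(\delta)$ satisfies
$\gamma^*\delta\gamma=\delta$, and that
$\cN(g^*\delta g)=g^{-1}\gamma g$. The next lemma is a Cayley transform
which works in every characteristic.

\begin{lem}\label{cayley}
$H^0=\{g^*(\omega+\bar\omega\gamma)g:\ \gamma\in J^0,\ g\in H^0\}$.
\end{lem}

\begin{proof}
Let $\gamma=1+x\in J^0$, so that $\omega+\bar\omega\gamma=1+\bar\omega x$.
We need $\bar\omega x\in\fa$, which is clear for $p\neq2$. For $p=2$ write
$x=h_1+\omega h_2$, with $h_1,h_2\in\fa$ hermitian. Then
$h_2=x+x^*=x^*x\in\fa^2$, and
$\bar\omega x=\bar\omega h_1+\omega\bar\omega h_2\in\fa$ by \eqref{small}.

For the converse, we first note that every hermitian $h\in H^0$ equals
$g^*g$ for some $g\in H^0$. Indeed, if $h=1+x\in H(r)$, then
$(1+\omega x)^*(1+\omega x)=h+\omega\bar\omega x^2$ is congruent to $h$
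modulo $H(r+1)$, and we can iterate.

Now let $\delta\in H^0$, put $\gamma=\cN(\delta)$, and define a hermitian
element $h\in H^0$ by
$$h^{-1}=\omega\delta^{-1}+\bar\omega(\delta^*)^{-1}.$$
Then $\delta=h(\omega+\bar\omega\gamma)$. From
$\gamma^*\delta\gamma=\delta$ and $\gamma^*\delta^*\gamma=\delta^*$ we get
$\gamma^*h\gamma=h$. Write $h=g^*g$. Then $g\gamma g^{-1}\in J^0$, and
$\delta=g^*(\omega+\bar\omega\,g\gamma g^{-1})g$.
\end{proof}

By a \emph{pair} we mean two invertible elements $(h,\gamma)$ with $h^*=h$
and $\gamma^*h\gamma=h$. An invertible element $g$ acts on pairs, and on
single invertible elements, by
$$(h,\gamma)\cdot g=(g^*hg,\,g^{-1}\gamma g),\qquad
\delta\cdot g=g^*\delta g.$$
Fix $n\geq1$, and for every place $v$ let
$$\cX_v=(\{1\}\times J_va_v^{2n}J_v)\cdot H_v,\qquad\cY_v=H_va_v^nH_v.$$
With $(h,\gamma)$ running over the pairs in $D$, $\delta$ over $D^\times$,
and $g$ over $D_\A^\times$, put
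\begin{align*}
\cE&=\{(h,\gamma,gH):\ (h,\gamma)\cdot g_v\in\cX_v\text{ for all }v\},\\
\cF&=\{(\delta,gH):\ \delta\cdot g_v\in\cY_v\text{ for all }v\}.
\end{align*}
An element $x\in D^\times$ acts on both sets: it acts through $x^{-1}$ on
$(h,\gamma)$ or $\delta$, and it replaces $g$ by $xg$.

\begin{lem}\label{count}
$\tr(T^{2n})=|D^\times\backslash\cE|$, and
$\tr(\Theta\tilde T^n)=|D^\times\backslash\cF|$.
\end{lem}

\begin{proof}
The group $D^\times$ acts freely on $D_\A^\times/H$. Indeed, a stabilizer
is finite and embeds in $H_{v_0}$, so it is a $p$-group, and a division
ring of characteristic $p$ has no element of order $p$.

The diagonal entry of $\Theta\tilde T^n$ at $g$ counts the cosets
$xH\subseteq Ha^nH$ with $\theta(g)xH=\delta gH$ for some
$\delta\in D^\times$. By freeness, this is the number of $\delta$ with
$g^*\delta g\in Ha^nH$. The last condition forces $g\in D_\A^1$, so the
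second formula follows.

In the same way, $\tr(T^{2n})$ is the number of $\U(k)$-orbits of
$(\gamma,gJ)\in\U(k)\times\U(\A)/J$ with $g^{-1}\gamma g\in Ja^{2n}J$. Let
$(h,\gamma,gH)\in\cE$. The $\U$-torsor $\{x:x^*x=h\}$ has points everywhere
locally. Its image under $\Nrd$ is trivial by the Hasse norm theorem, and
$\mathrm H^1(k,\SU)=1$ by \cite{Ha}, so the torsor is trivial. Thus every
orbit in $\cE$ has a representative with $h=1$, unique up to $\U(k)$. For
such a representative, $gH$ meets $\U(\A)$ in a single coset of $J$.
Moreover, $(1,\gamma')\in\cX_v$ if and only if
$\gamma'\in J_va_v^{2n}J_v$. This gives the first formula.
\end{proof}

Suppose that $\gamma\in D^\times$ \emph{occurs}, meaning that it is the
second entry of an element of $\cE$, or equals $\cN(\delta)$ for an element
$(\delta,gH)$ of $\cF$. Then $\gamma^*$ is conjugate to $\gamma^{-1}$. So
the conjugation of $K$ extends to the field $K'=K[\gamma]$ by
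$\bar\gamma=\gamma^{-1}$. If $k'$ is the fixed field, then
$K'=K\otimes_kk'$. For any $\beta\in D_v$ with $\gamma^*\beta\gamma=\beta$
we have
\begin{equation}\label{bar}
x^*\beta=\beta\bar x\qquad(x\in K_v').
\end{equation}
In particular, if $(h,\gamma)$ is a pair and $u\in K_v'^\times$ satisfies
$u=\gamma\bar u$, then $\cN(hu)=\gamma$.

\begin{prop}\label{match}
Suppose that $\gamma$ occurs. There is an id\`ele $(u_v)$ of $K'$ such that
for every $v$ we have $u_v=\gamma\bar u_v$, $\ \mu_v(\Nm_{K'/K}u_v)=1$, and
\begin{equation}\label{iff}
(h,\gamma)\cdot g\in\cX_v\iff(hu_v)\cdot g\in\cY_v
\end{equation}
for all pairs $(h,\gamma)$ in $D_v$ and all $g\in D_v^\times$.
\end{prop}

\begin{proof}
{\it Case 1: $v\notin\cP$.} Here $\cY_v=\cD_v^\times$, and $\cX_v$ consists
of all the pairs with both entries in $\cD_v^\times$. Since $\gamma$
occurs, it is conjugate to an element of $\cD_v^\times$. So the ring
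$B=\cO_{K_v}[\gamma,\gamma^{-1}]$ is finite over $\cO_{k_v}$. Let $B_0$ and
$B_1$ be the sets of fixed points in $B$ of $x\mapsto\bar x$ and of
$x\mapsto\gamma\bar x$. As $K_v/k_v$ is unramified, Galois descent gives
$B_1\otimes_{B_0}B=B$. Thus $B_1$ is an invertible module over the
semilocal ring $B_0$, and so it is free. Let $u_v$ be a generator. It is a
unit of $B$, so the unramified character $\mu_v$ is trivial on its norm.

Each side of \eqref{iff} implies $g^{-1}\gamma g\in\cD_v^\times$. Under
this condition $g^{-1}u_vg\in\cD_v^\times$, and then
$(hu_v)\cdot g=(g^*hg)(g^{-1}u_vg)$ is a unit if and only if $g^*hg$ is.

{\it Case 2: $v\in\cP$.} By Lemmas \ref{contract} and \ref{cayley}, $\cX_v$
and $\cY_v$ are the unions of the $H_v$-orbits of
\begin{equation}\label{reps}
(1,\,a_v^{2n}\gamma_0)\qquad\text{and}\qquad
a_v^n(\omega+\bar\omega\gamma_0)\qquad(\gamma_0\in J_v^0),
\end{equation}
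respectively. Let $\gamma'=a_v^{2n}\gamma_0$. The eigenvalues of $\gamma_0$
are units. Hence $a_v^n$ is determined by $\gamma'$, and is a polynomial in
it: it acts as $y_v^i$ on the part of $K_v^d$ where the eigenvalues of
$\gamma'$ have the absolute value of $y_v^{2i}$. (For $v\neq v_0$ there is
nothing to check.) Therefore
$$u(\gamma')=a_v^n(\omega+\bar\omega\gamma_0)\in K_v[\gamma']^\times$$
extends to a well defined, conjugation-equivariant function on the set
$\Omega$ of all the $D_v^\times$-conjugates of such elements $\gamma'$.
From
$$\gamma'\,\overline{u(\gamma')}
=a_v^{2n}\gamma_0\,a_v^{-n}(\bar\omega+\omega\gamma_0^{-1})=u(\gamma')$$
we see that the map $\Psi(h,\gamma')=hu(\gamma')$, defined on the pairs
with $\gamma'\in\Omega$, satisfies $\cN(\Psi(h,\gamma'))=\gamma'$. So
$\Psi$ is injective. It is equivariant, and $\Psi(\cX_v)=\cY_v$ by
\eqref{reps}. Since $\gamma$ occurs, it lies in $\Omega$, and
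$u_v=u(\gamma)$ satisfies \eqref{iff}.

Finally, $u_v=su'$ with $s,u'\in K_v'$, where $s$ is conjugate to $a_v^n$
and $u'$ is conjugate to an element of $H_v$. The components of
$\Nm_{K'/K}(s)$ are powers of $y_v$, and
$\Nm_{K'/K}(s)^{d/[K':K]}=\Nrd(s)=1$. So $\Nm_{K'/K}(s)=1$. The norm of
$u'$ is a product of $[K':K]$ eigenvalues of $u'$, so it lies in the kernel
of $\mu_v$ by the choice of $m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{trace}]
Partition the orbits of Lemma \ref{count} according to the conjugacy class
of $\gamma$, respectively of $\cN(\delta)$. Fix an element $\gamma$ which
occurs, and let $\cE_\gamma$ and $\cF_\gamma$ be the parts of $\cE$ and
$\cF$ lying over it. It is enough to find a bijection
$\cE_\gamma\to\cF_\gamma$ which commutes with the centralizer of $\gamma$
in $D^\times$.

By Hilbert's Theorem 90 there is $u_0\in K'^\times$ with
$u_0=\gamma\bar u_0$. Then $\sigma=(u_v/u_0)_v$ is an id\`ele of $k'$. By
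class field theory \cite[Chaps.~XII--XIII]{We}, the quadratic character of
$K'/k'$ is $\eta\circ\Nm_{k'/k}$, whether or not $k'/k$ is separable. Its
value on $\sigma$ is
$$\mu(\Nm_{K'/K}\sigma)
=\mu(\Nm_{K'/K}u_0)^{-1}\prod_v\mu_v(\Nm_{K'/K}u_v)=1.$$
Hence $\sigma=\sigma_0\,l\bar l$, with $\sigma_0\in k'^\times$ and $l$ an
id\`ele of $K'$. The element $u=\sigma_0u_0\in K'^\times$ satisfies
$u=\gamma\bar u$, and $u_v=u\,l_v\bar l_v$ for all $v$. Consider the map
$$(h,\gamma,gH)\longmapsto(hu,\ lgH).$$

By \eqref{bar}, $(hu)\cdot(l_vg_v)=(hu_v)\cdot g_v$. So by \eqref{iff} the
left side is in $\cE$ if and only if the right side is in $\cF$. The map
$h\mapsto hu$ is a bijection from the pairs $(h,\gamma)$ to the solutions
of $\cN(\delta)=\gamma$. Indeed, for such a solution
$\delta^*=\delta\gamma^{-1}$, and \eqref{bar} gives
$(\delta u^{-1})^*=\delta\bar u^{-1}\gamma^{-1}=\delta u^{-1}$. Thus we
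have a bijection $\cE_\gamma\to\cF_\gamma$. It commutes with the
centralizer of $\gamma$, because $u$ and $l$ do.
\end{proof}

\section{The Ramanujan property}\label{sec:ram}

We keep the notation of Section \ref{sec:trace}, and recall two facts about
Jacquet modules, which hold in any characteristic. Consider a connected
reductive group over $k_{v_0}$, a cocharacter $\lambda$ of its derived
group, and $a=\lambda(y_{v_0})$. Let $N$ be the unipotent radical
contracted by $a$. Let $C=C^+C^0C^-$ be a compact open subgroup with an
Iwahori factorization, such that $aC^+a^{-1}\subseteq C^+$ and
$a^{-1}C^-a\subseteq C^-$. The number $c=|CaC/C|$ does not depend on $C$.
Let $\pi$ be an irreducible unitary representation, and $\pi_N$ its
unnormalized Jacquet module.
\begin{itemize}
\item[(J1)] The non-zero eigenvalues of the operator of $CaC$ on $\pi^C$
are $c$ times the eigenvalues of $a$ on $(\pi_N)^{C^0}$
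\cite[\S\S3.3, 4.1]{Ca}.
\item[(J2)] $\pi$ is tempered if and only if, for every $\lambda$, all the
eigenvalues of $a$ on $\pi_N$ have absolute value at most $c^{-1/2}$
\cite[Prop.~III.2.2]{Wa}.
\end{itemize}

The next statement is, in substance, the Ramanujan property for inner forms
of \cite{LSV1,Fi}. We include the deduction from the published theorems.

\begin{prop}\label{inner}
Every eigenvalue $\beta$ of $\tilde T$ satisfies $|\beta|=\kappa^2$ or
$|\beta|\leq\kappa$.
\end{prop}

\begin{proof}
Let $\xi$ be an id\`ele of $K$ with $|\xi|\neq1$. Extension by zero embeds
the functions on $Y$ in $L^2(D^\times\xi^\Z\backslash D_\A^\times)$, and
this quotient is compact. So $\beta$ is an eigenvalue on $\Pi^H$, for an
irreducible unitary automorphic representation $\Pi$ of $D_\A^\times$. By
(J1) and (J2), it suffices to show that $\Pi_{v_0}$ is tempered or
one-dimensional.

Let $w_1$ be a place of $K$ over $w$. As $H_w$ is normal in $D_w^\times$
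with abelian quotient, $\Pi_{w_1}$ is a unitary character $\chi\circ\Nrd$.
By the main theorem of \cite{BR}, there is a discrete automorphic
representation $\Pi'$ of $\GL_d(\A_K)$ such that $\Pi'_{v_0}=\Pi_{v_0}$,
and such that the character of $\Pi'_{w_1}$ equals $\pm\chi\circ\det$ on
the regular elliptic set.

Expand $\Pi'_{w_1}$ in standard modules, which all have the same cuspidal
support as $\Pi'_{w_1}$. On the elliptic set, properly induced characters
vanish, and essentially square-integrable ones are linearly independent
\cite{Ba}. So the Steinberg representation twisted by $\chi$ appears in the
expansion. Hence the cuspidal support of $\Pi'_{w_1}$ has a member with
real exponent $(d-1)/2$.

By \cite{MW}, $\Pi'$ is a constituent of the representation induced from
$\rho|\det|^{(j-1)/2}\otimes\dots\otimes\rho|\det|^{(1-j)/2}$, where $\rho$
is a unitary cuspidal representation of $\GL_i(\A_K)$ and $d=ij$. By
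\cite[Thm.~VI.10]{Laf}, $\rho$ is tempered at every place. So the real
exponents in the cuspidal support of $\Pi'_{w_1}$ are at most
$(i-1)/2+(j-1)/2$. This gives $ij-1\leq i+j-2$, that is, $i=1$ or $j=1$. In
the first case $\Pi'$ is a character, and in the second it is tempered
everywhere.
\end{proof}

\begin{thm}\label{tempered}
Every irreducible $\U(k_{v_0})$-subrepresentation of
$L^2(\U(k)\backslash\U(\A)/J_w)$ is tempered or one-dimensional.
\end{thm}

\begin{proof}
The quotient $\U(k)\backslash\U(\A)$ is compact. So such a
subrepresentation $\pi$ is the component at $v_0$ of an automorphic
representation with a non-zero $J_w$-fixed vector. Assume that $\pi$ is not
one-dimensional. Let $\lambda$ be non-trivial, and let $\alpha/\kappa$ be
an eigenvalue of $a$ on $\pi_N$. By (J2), we have to show that
$|\alpha|\leq\sqrt\kappa$.

Take $\cP$ and $m$ so large that the eigenvalue appears on
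$(\pi_N)^{J_{v_0}^0}$, and that the component at each $v\neq v_0$ has a
non-zero $J_v$-fixed vector. By (J1), $\alpha$ is a non-zero eigenvalue of
$T$. Summing Theorem \ref{trace} over $n$ gives an identity of rational
functions of $s$,
$$\sum_i\frac{\alpha_i^2s}{1-\alpha_i^2s}
=\tr\big(\Theta\,s\tilde T(1-s\tilde T)^{-1}\big),$$
where the $\alpha_i$ are the eigenvalues of $T$, with multiplicity. Terms
on the left with a common pole are equal, so they do not cancel, and there
is a pole at $s=\alpha^{-2}$. Hence $\alpha^2$ is an eigenvalue of
$\tilde T$. By Proposition \ref{inner}, $|\alpha|\leq\sqrt\kappa$ or
$|\alpha|=\kappa$.

Suppose $|\alpha|=\kappa$, and let $\varphi\in\pi^{J_{v_0}}$ be a unit
eigenvector. Then $\langle\pi(a^n)\varphi,\varphi\rangle=(\alpha/\kappa)^n$
does not tend to zero. By the Howe--Moore theorem \cite{HM}, $\pi$ has a
non-zero vector fixed by $\SU(k_{v_0})$. This subgroup is normal with
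abelian quotient, so $\pi$ is one-dimensional, contrary to our assumption.
\end{proof}

\begin{cor}\label{congr}
Let $J'$ be a compact open subgroup of the ad\`elic points of $\U$ away
from $v_0$, which contains $J_w$. Then $\Lambda=\U(k)\cap J'$ is a
cocompact lattice in $\U(k_{v_0})$, and every irreducible subrepresentation
of $L^2(\Lambda\backslash\U(k_{v_0}))$ is tempered or one-dimensional.
\end{cor}

\begin{proof}
The space $\Lambda\backslash\U(k_{v_0})$ is an open and closed orbit in the
compact space $\U(k)\backslash\U(\A)/J'$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{exist}]
Write $F=\F_q((y))$, let $k=\F_q(y)$, and let $v_0$ be the place $y=0$. By
Krasner's lemma there is a separable quadratic extension $K/k$ with
$K_{v_0}=E$. Choose a place $w$ which splits in $K$. Let $D$ be the
division algebra over $K$ with invariants $1/d$ and $-1/d$ at the two
places over $w$, and $0$ elsewhere. Its corestriction to $k$ is trivial, so
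it has an involution $*$ of the second kind \cite[Thm.~3.1]{KMRT}.

Identify $D_{v_0}$ with $\End(V)$. The adjoint involution of $V$ is
$x\mapsto h_0^{-1}x^*h_0$, for some hermitian $h_0\in D_{v_0}^\times$. The
orbit $\{g^*h_0g\}$ is open in the space of hermitian elements, because the
differential $x\mapsto x^*h_0+h_0x$ is onto. So it contains some $h\in D$.
After replacing $*$ by $x\mapsto h^{-1}x^*h$, we have $\U(F)\cong\U(V)$.

Now shrink $J'$ at a third place, through normal subgroups. Corollary
\ref{congr} gives a decreasing chain of normal subgroups of finite index in
a cocompact lattice, with trivial intersection, all having Ramanujan
quotients. Their minimal displacement on $\B(V)$ tends to infinity. So all
but finitely many of the quotients are simplicial complexes covered by
$\B(V)$, and their sizes are unbounded.
\end{proof}

\begin{proof}[Proof of Corollary \ref{all}]
A cocompact lattice in $\mathbf G(F)$ is arithmetic \cite{Ma,Ve}, so it
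comes from an anisotropic absolutely almost simple group over a global
function field. Such groups have type $A$ \cite{Ha}. Over $F$, a simply
connected group of type $A$ is either $\SL_n(\Delta)$, for a central
division algebra $\Delta$, or $\SU(V)$. The first case is treated in
\cite{Fi}, and the second is Theorem \ref{exist}.
\end{proof}

\section{Finite quotients of $\B$}\label{sec:fin}

We return to the algebra of Section \ref{sec:alg}, with $d\geq3$. Let
$f\in\F_q[\tau]$ be a polynomial of degree $e$, prime to $y$. Reduction
modulo $f$ maps $\tGamma$ into the unitary group of $\cA/f\cA$. Let
$\Gamma(f)$ be the normal subgroup of $\Gamma$ formed by the elements which
become central in this algebra.

\begin{lem}\label{radius}
If $g\in\tGamma$ is central modulo $f$ and $\partial(L_0,gL_0)<e$, then
$g\in K$.
\end{lem}

\begin{proof}
Let $m=\partial(L_0,gL_0)$. Then $x=y^mg$ lies in $\cA$. Since
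$\ord_0(g)=\ord_\infty(g)=0$, it involves only powers $z^i$ with
$|i|\leq dm$. The same is true of $zxz^{-1}-x$, and of $\alpha x-x\alpha$
for $\alpha\in\F_{q^d}$. These elements are multiples of $f$. In a non-zero
multiple of $f$, the extreme exponents of $z$ differ by at least
$2de>2dm$. So they all vanish, and $x$ is central.
\end{proof}

\begin{thm}\label{quot}
If $e\geq3$, the Cayley complex of $\Gamma/\Gamma(f)$ is isomorphic to
$\Gamma(f)\backslash\B$. It is a Ramanujan complex covered by $\B$.
\end{thm}

\begin{proof}
In cases (u) and (r), the isomorphism and the covering property follow from
Lemma \ref{radius} and Proposition \ref{cover}. In case (s), vertices at
distance at most $4$ in the $1$-skeleton have representatives with
$y^2L^1\subseteq L'^1\subseteq y^{-2}L^1$, and then $\partial(L,L')\leq2$.
So a non-trivial element of $\Gamma(f)$ moves every vertex by at least $5$.
Hence $\B$ covers the quotient, and cliques lift to cliques. The quotient
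is therefore the clique complex of the Cayley graph with respect to
\eqref{gens-s}.

The algebra $D$ satisfies the assumptions of Section \ref{sec:trace}. By
definition $\tGamma=\U(k)\cap J'$, where $J'$ is the product of $J_w$ and
the unitary groups of the completions of $\cA$ at the places $v\neq v_0,w$.
The condition $g\equiv1\pmod f$ does not change the factor $J_w$. So
Corollary \ref{congr} applies to the subgroup defined by this condition.
Its image in $\Gamma$ is contained in $\Gamma(f)$, and therefore
$\Gamma(f)\backslash\B$ is Ramanujan.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $\beta\in\overline{\F}_q^\times$ have order $q^e-1$ if
$G_0=\PSL_d(q^e)$, and order $q^e+1$ if $G_0=\PSU_d(q^e)$. Then
$\beta+\beta^{-1}\in\F_{q^e}$. If it belonged to a proper subfield
$\F_{q^{e'}}$, we would have $\beta^{q^{e'}}=\beta^{\pm1}$. This is
impossible, as $q^{e'}+1<q^e-1$ for $e\geq3$. So the minimal polynomial $f$
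of $\beta+\beta^{-1}$ over $\F_q$ has degree $e$.

The ring $R/fR$ is $\F_{q^e}\times\F_{q^e}$ in the first case and
$\F_{q^{2e}}$ in the second. Accordingly, the unitary group of $\cA/f\cA$
is $\GL_d(q^e)$ or $\U_d(q^e)$, and $G=\Gamma/\Gamma(f)$ embeds in
$\PGL_d(q^e)$ or $\PGU_d(q^e)$. Its Cayley complex is as required, by
Proposition \ref{local} and Theorem \ref{quot}.

Since $d\geq3$, the group $\SU(F)$ is not compact. By strong approximation
\cite{Pr}, $\tGamma\cap\SU(k)$ is dense in the group of integral points of
$\SU$ at the place $f$. The group scheme is smooth there, so
$\tGamma\cap\SU(k)$ maps onto $\SL_d(q^e)$ or $\SU_d(q^e)$. Thus
$G\supseteq G_0$.

In cases (u) and (r), let $g\in\tGamma$ and $r=\Nrd(g)$. This is a unit of
$R[1/y]$ with $r\bar r=1$. Hence it has order zero at the unique place over
$v_0$. It also has order zero at $t=0$. So it is a constant, and $r=\pm1$.
This gives $[G:G_0]\leq2$. If $q$ is even then $r=1$, and if $d$ is odd
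then one of $\pm g$ has reduced norm $1$. In both cases $G=G_0$.
\end{proof}

We collect the steps of the construction. The first two do not depend on
$e$.

\begin{algo}
Let $q$, $d$, $e$, $V$ and $G_0$ be as in Theorem \ref{main}.
\begin{enumerate}
\item Choose $b$ and $\varpi$ as in Section \ref{sec:alg}, and list the
generators \eqref{gens}, or \eqref{gens-s} in case (s). They can be
produced one at a time from \eqref{gL} with $m=1$, by linear algebra in
$\cA/\varpi^2\cA$ and one square root in $\F_{q^d}$.
\item In cases (u) and (r), form the family \eqref{blocks}. The set
attached to $Q/\varpi$ consists of the $Q'/\varpi\in\Sigma$ for which the
greatest common left divisor of $Q$ and $\varpi$ is a left divisor of $Q'$.
\item Choose $\beta$ as in the last proof. Send $\alpha\in\F_{q^d}$ to
$\diag(\alpha,\alpha^q,\dots,\alpha^{q^{d-1}})$. Send $z$ to the matrix
with $1$ in the entries $(i,i+1)$, with $\beta$ in the entry $(d,1)$, and
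with zeros elsewhere.
\item The images of the generators generate a copy of $G$ in
$\PGL_d(\F_{q^d}(\beta))$. Form its Cayley complex.
\end{enumerate}
\end{algo}

\section{An example}

Take case (u), with $q=2$ and $d=3$. Then $\varpi=t^2+t+1$, and $\B$ is the
biregular tree with degrees $9$ and $3$. Write $\F_8=\F_2[\xi]$, where
$\xi^3=\xi+1$, and let
$$B_1=z^2+\xi z+1,\qquad B_2=\xi^2z^2+\xi^6z+\xi^3,\qquad
B_3=\xi^6z^2+\xi^3z+\xi^2.$$
For $\alpha_0,\alpha_1,\alpha_2\in\F_8^\times$, the reduced norm of
$\alpha_2z^2+\alpha_1z+\alpha_0$ is
$\varpi+t\cdot\tr(\alpha_0\alpha_1^2\alpha_2^4)$. So each $B_i$ has reduced
norm $\varpi$. Multiplying out, one finds that
$$B_iB_i^*=z^2+\xi^4z+\xi^2+z^{-1}\xi^4+z^{-2}$$
for all three values of $i$. Hence $B_i^{-1}B_j\in\Gamma$.

The lattice $B_i^{-1}L_0$ contains $L_0$ with index $4$, and it contains
the three self-dual lattices $B_i^{-1}B_jL_0$. So each of the sets
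$$\{B_i^{-1}B_1,\ B_i^{-1}B_2,\ B_i^{-1}B_3\}\qquad(i=1,2,3)$$
belongs to $\cS$. Replacing $\xi$ by $\xi^2$ and by $\xi^4$ gives six more.
No two of the nine polynomials involved differ by a constant factor on the
left, so the nine sets are distinct. Together with $\{1\}$ they make up
$\cS$.

For $e=3$, the choice $f=\tau^3+\tau+1$ gives $G=\PSU_3(8)$, and the choice
$f=\tau^3+\tau^2+1$ gives $G=\PSL_3(8)$. In both cases $\Cay(G;\cS)$ is a
bipartite graph with $|G|$ vertices of degree $9$ and $3|G|$ vertices of
degree $3$. By Theorem \ref{quot}, each of its eigenvalues other than
$\pm\sqrt{27}$ lies in the spectrum of the tree: it is either $0$, or has
absolute value between $\sqrt2$ and $3\sqrt2$.

\section{Glossary}

\noindent $\B=\B(V)$ --- the building of $\SU(V)$ (Section \ref{sec:build})

\noindent $L_0$, $\partial$ --- the base self-dual lattice, and the metric
on self-dual lattices

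\noindent $\cA=\F_{q^d}[z,z^{-1}]$, with center $R=\F_q[t,t^{-1}]$, where
$t=z^d$

\noindent $D$, $K$, $k$ --- the division algebra, its center, and the
subfield of $K$ fixed by $*$ (general in Sections
\ref{sec:trace}--\ref{sec:ram})

\noindent $v_0$, $w$ --- the place of the building, and a split place over
which $D$ stays a division algebra

\noindent $\varpi$ --- a generator of the radical of $\cO_E$

\noindent $\tGamma$, $\Gamma$, $\Gamma(f)$ --- the lattice, its quotient by
scalars, and a congruence subgroup

\noindent $\Sigma$, $\cS$ --- the generators together with $1$, and the
family of shadows containing $1$

\noindent $\theta(g)=(g^*)^{-1}$ and $\cN(\delta)=\theta(\delta)\delta$

\noindent $J$, $H$ and $T$, $\tilde T$ --- the levels and the Hecke
operators for $\U$ and $D^\times$; the operators have degrees $\kappa$ and
$\kappa^2$

\end{document}
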